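\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\eps}{\varepsilon}

\title[Belinskaya's theorem up to countable ambiguity]{Belinskaya's theorem up to countable
  ambiguity\\ for amenable groups and multidimensional flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Belinskaya's theorem identifies \(\LL^1\) orbit equivalence of ergodic transformations with flip
  conjugacy, and it fails for \(\Z^2\).  We prove that it survives, up to a countable ambiguity, on
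  the extensions of a single action.  Every infinite finitely generated amenable group, and every
  \(\R^d\), has a free ergodic zero-entropy action \(Z\) such that no free ergodic action is
  \(\LL^1\) orbit equivalent to uncountably many pairwise nonconjugate extensions of \(Z\).
  Consequently, every infinite finitely generated amenable group has continuum many
  \(\LL^1\) orbit inequivalent actions of each entropy, and their \(\LL^1\) full groups cannot be
  classified by countable structures.  We also show that every even Kakutani class of
  \(\Z^d\)-actions contains continuum many \(\LL^1\) orbit inequivalent actions.

  The main tool is a matching lemma for random linear codes.  It takes the place of property~(T)
  in the separability arguments known from nonamenable groups.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

All free ergodic probability measure-preserving actions of countably infinite amenable groups are
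orbit equivalent~\cite{Dye,OW}.  One may hope to recover some of the dynamics by also recording the
geometry of the orbits.  Let \(G\) be a finitely generated group with a word norm, or \(\R^d\) with
the supremum norm.  A free action \(T\) of \(G\) on \((X,\mu)\) puts on each orbit the metric
\(d_T(x,T^gx)=|g|\).  Its \emph{\(\LL^1\) full group}~\cite{LM,LMS} is the group of
measure-preserving transformations \(U\) with \(\int d_T(x,Ux)\,d\mu<\infty\).  We say that two free
actions on \((X,\mu)\) form an \emph{\(\LL^1\) pair} if they have the same orbits and each takes
values in the \(\LL^1\) full group of the other.  Actions are \emph{\(\LL^1\) orbit equivalent} if
they have conjugates that form an \(\LL^1\) pair.  For free ergodic actions, this holds whenever the
\(\LL^1\) full groups are abstractly isomorphic~\cite[Prop.~4.21]{LMS}.

In dimension one the picture is complete.  Belinskaya~\cite{Bel} proved that \(\LL^1\) orbit
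equivalent ergodic transformations are flip conjugate.  Slutsky~\cite{Slu} recently proved that
\(\LL^1\) orbit equivalent free ergodic flows are conjugate after a rescaling of time.  For
transformations, no weaker integrability condition suffices~\cite{CJLT,CP}.

Much less is known for other groups.  Fieldsteel and Friedman~\cite{FF} showed that for \(\Z^d\),
\(d\ge2\), neither discrete spectrum nor mixing is preserved, so Belinskaya's theorem has no literal
extension.  Austin~\cite{Aus} proved that entropy is preserved for all infinite finitely generated
amenable groups (see also~\cite{KL}).  He also showed that for \(\Z^d\), \(\LL^1\) orbit equivalence
implies Kakutani equivalence in the sense of~\cite{Kat,dJR}.  These results leave two basic
questions.  For a general amenable group, is anything besides entropy remembered?  For \(\Z^d\) and
\(\R^d\), is anything besides the Kakutani class remembered?  To our knowledge, both were open.

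We answer both questions by showing that, on a large class of actions, nearly everything is
remembered.

\begin{theorem}
  \label{thm:main}
  Let \(G\) be an infinite finitely generated amenable group, or let \(G=\R^d\).  There is a free
  ergodic zero-entropy action \(Z\) of \(G\) with the following property.  For every free ergodic
  action \(S\) of \(G\), the extensions of \(Z\) that are \(\LL^1\) orbit equivalent to \(S\) fall
  into countably many conjugacy classes.

  In particular, among the ergodic extensions of \(Z\), the abstract \(\LL^1\) full group determines
  the conjugacy class up to countably many possibilities.
\end{theorem}

The extensions of \(Z\) are plentiful.  Every ergodic action is a factor of one that has the same
entropy, namely an ergodic joining with \(Z\).  The complexity of conjugacy therefore passes to
\(\LL^1\) orbit equivalence.

\begin{corollary}
  \label{cor:nonclassification}
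  Let \(\Gamma\) be an infinite finitely generated amenable group and let \(h\in[0,\infty]\).  There
  are continuum many free ergodic actions of \(\Gamma\) of entropy \(h\), no two of which are
  \(\LL^1\) orbit equivalent.  Moreover, on the free ergodic actions of entropy \(h\), no
  equivalence relation that contains conjugacy and is contained in \(\LL^1\) orbit equivalence is
  classifiable by countable structures.
\end{corollary}

The last assertion applies to isomorphism of \(\LL^1\) full groups and to bounded orbit equivalence.
It is an amenable counterpart of the theorem of Epstein, Ioana, Kechris, and Tsankov~\cite{IKT} on
unrestricted orbit equivalence for nonamenable groups.  The next theorem answers the second
question, inside every Kakutani class.

\begin{theorem}
  \label{thm:kakutani}
  Every free ergodic action of \(\Z^d\) is evenly Kakutani equivalent to continuum many actions
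  whose suspension \(\R^d\)-flows are pairwise not \(\LL^1\) orbit equivalent.  These actions are
  themselves pairwise not \(\LL^1\) orbit equivalent, and their \(\LL^1\) full groups are pairwise
  nonisomorphic.
\end{theorem}

Every free ergodic \(\R^d\)-flow is Kakutani equivalent to a suspension~\cite{Kat}, and Kakutani
equivalent \(\Z^d\)-actions have Kakutani equivalent suspensions~\cite{dJR}; see~\cite{KKVW} for a
recent account of this notion for flows.  Hence every Kakutani class of free ergodic \(\R^d\)-flows
also gives rise to continuum many \(\LL^1\) full groups.

Theorem~\ref{thm:main} is weaker than its one-dimensional models in three respects.  It concerns
extensions of \(Z\), it leaves a countable ambiguity, and its proof uses integrability in both
directions.

The proof ends with a separability argument of the kind introduced by Connes~\cite{Con} and used for
orbit equivalence in~\cite{GP,Hj2,Ioa}.  In those works, property~(T) or its relative form turns
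approximate agreement of two actions into exact agreement on a set of positive measure.  Here the
same effect comes from a hierarchy of error-correcting codes written along the orbits of \(Z\).  The
main new ingredient is the matching lemma of Section~\ref{sec:matching}.  We combine it with a
finitary and uniform version of Austin's observation~\cite{Aus} that an integrable cocycle carries
little information on a sparse set.  For \(\R^d\), the codewords are slight dilations of a single
pattern.  A Kakutani equivalence can match them, but an \(\LL^1\) orbit equivalence cannot, because
it must respect volume.  Hierarchies of words that cannot be matched go back to Feldman~\cite{Fel}
and to Ornstein, Rudolph, and Weiss~\cite{ORW}.

\section{A matching lemma}
\label{sec:matching}

Vectors \(v_p\in\F_q^k\), indexed by a set \(P\) of size \(N\), define a linear code: a \emph{label}
\(a\in\F_q^k\) is encoded by the word \((\langle v_p,a\rangle)_{p\in P}\).  Suppose that a set is
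cut into blocks of size \(N\) in two ways and that every block carries a codeword.  The two symbols
at a point certainly agree if its two blocks have the same label and the point has the same position
in both.  We show that a large number of other agreements is possible only for very atypical labels.
The code is chosen by the usual random argument.

\begin{lemma}
  \label{lem:code}
  Let \(\theta<1\) and \(q\ge2^{4/\theta}\) be powers of two.  For every sufficiently large power of
  two \(N\), with \(k=\theta N\ge4\) and \(|P|=N\), there are vectors \(v_p\in\F_q^k\), \(p\in P\),
  such that:
  \begin{itemize}
  \item[(C1)] any \(k/2\) of them are linearly independent;
  \item[(C2)] any \(2k\) of them span \(\F_q^k\);
  \item[(C3)] for any \(8k\) distinct indices \(p_1,\dots,p_{4k},p'_1,\dots,p'_{4k}\), the pairs
    \((a,a')\) satisfying \(\langle v_{p_i},a\rangle=\langle v_{p'_i},a'\rangle\) for all \(i\) form
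    a space of dimension less than \(k/2\).
  \end{itemize}
\end{lemma}

\begin{proof}
  Choose the vectors independently and uniformly.  A union bound over index sets and linear
  relations shows that (C1) fails with probability at most \(2^Nq^{k/2}q^{-k}\le2^{-N}\).  A union
  bound over index sets and hyperplanes shows that (C2) fails with probability at most
  \(2^Nq^kq^{-2k}\).  In (C3), the vectors \((v_{p_i},-v_{p'_i})\in\F_q^{2k}\) are independent and
  uniform.  There are at most \(q^{k^2}\) subspaces of dimension \(k/2\), and each is annihilated by
  all \(4k\) vectors with probability \(q^{-2k^2}\).  Thus (C3) fails with probability at most
  \(N^{8k}q^{-k^2}\).  All three bounds tend to zero.
\end{proof}

Fix such vectors.  A \emph{diagram} consists of finite sets \(E,I,I'\) and two injections
\[E\ni e\mapsto(i_e,p_e)\in I\times P,\qquad E\ni e\mapsto(i'_e,p'_e)\in I'\times P.\]
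We view it as a bipartite multigraph in which the edge \(e\) joins \(i_e\) to \(i'_e\).  All degrees
are at most \(N\).  A labeling \(a\in(\F_q^k)^I\) is \emph{admissible} if there is
\(a'\in(\F_q^k)^{I'}\) such that
\begin{equation}
  \label{eq:admissible}
  \langle v_{p_e},a_{i_e}\rangle=\langle v_{p'_e},a'_{i'_e}\rangle
  \quad\text{and}\quad (p_e,a_{i_e})\ne(p'_e,a'_{i'_e})\qquad\text{for every }e\in E.
\end{equation}

\begin{lemma}
  \label{lem:matching}
  If \(|E|\ge448k|I'|\), then the proportion of admissible labelings is at most
  \(q^{-\theta|E|/36}\).
\end{lemma}

\begin{proof}
  We may assume that an admissible labeling exists.  Call a pair \((i,i')\), and the edges joining
  it, \emph{heavy} if there are at least \(14k\) such edges.  The other edges are \emph{light}.

  Suppose that at least half of the edges are heavy, and consider a heavy pair \((i,i')\).  Its
  edges have distinct values of \(p_e\) and distinct values of \(p'_e\).  Fewer than \(2k\) of them
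  have \(p_e=p'_e\), since otherwise (C2) would give \(a_i=a'_{i'}\) and violate the inequality
  in~\eqref{eq:admissible}.  At least \(12k\) edges remain, and each of the corresponding sets
  \(\{p_e,p'_e\}\) meets at most two others.  So \(4k\) of these sets are pairwise disjoint.  By
  (C3), admissibility confines \(a_i\) to a fixed subspace of dimension less than \(k/2\).  At least
  \(|E|/(2N)\) vertices of \(I\) belong to heavy pairs, which gives the bound \(q^{-\theta|E|/4}\).

  Suppose now that at least half of the edges are light.  A \emph{star} is a set of \(2k\) light
  edges with a common vertex in \(I'\), called its center.  Take a maximal family of stars with
  distinct centers such that every \(i\in I\) lies on at most \(k/2\) of the chosen edges.  Let
  \(m\) be the number of stars.  Call \(i\in I\) \emph{full} if it lies on more than \(k/4\) chosen
  edges.  There are at most \(8m\) full vertices.

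  A vertex \(i'\in I'\) that is not a center has fewer than \(112k\) light edges to vertices that
  are not full.  Indeed, if \(n<14k\) light edges join it to such a vertex, keep
  \(\min(n,k/4)\ge n/56\) of them.  Out of \(112k\) edges we would keep at least \(2k\), and could
  add another star.  Counting the light edges, we obtain
  \[|E|/2\le mN+8mN+112k|I'|\le9mN+|E|/4,\]
  so \(m\ge|E|/(36N)\).  By (C1), the linear map sending \(a\) to the \(2km\) symbols
  \(\langle v_{p_e},a_{i_e}\rangle\) on the chosen edges is onto.  By~\eqref{eq:admissible}, it
  sends admissible labelings into a subspace of dimension at most \(km\), parametrized by the labels
  of the centers.  Their proportion is thus at most \(q^{-km}\le q^{-\theta|E|/36}\).
\end{proof}

\section{A countability criterion}
\label{sec:countability}

Actions on probability spaces are Borel and measure-preserving, and the spaces are standard.  We
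discard invariant null sets freely; in particular, factor maps are taken to be equivariant
everywhere.  The following lemma is our substitute for the conjugacy criterion of Katznelson that is
used in dimension one~\cite{CJLT,Slu}.

\begin{lemma}
  \label{lem:countability}
  Let \(G\) be as in Theorem~\ref{thm:main}, and fix a free Borel action of \(G\) on a standard
  Borel space \(\Omega\).  Let \(c_0,c_1,\dots\) be finite-valued Borel functions on \(\Omega\) such
  that any two points at which all \(c_j\) agree lie in the same orbit.  Let \(\mathcal T\) be a
  family of pairs \((T,z)\), where the \(T\) are ergodic actions on \((X,\mu)\) with the same orbits
  and \(z:X\to\Omega\) is \(T\)-equivariant.  Suppose that for some \(J\ge1\),
  \[\mu\bigl(c_{j-1}\circ z=c_{j-1}\circ z'\ \text{ and }\ c_j\circ z\ne c_j\circ z'\bigr)\le2^{-j}\]
  for all \(j>J\) and all \((T,z),(T',z')\in\mathcal T\).  Then \(\mathcal T\) splits into countably
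  many subfamilies such that, for \((T,z)\) and \((T',z')\) in the same subfamily, there is a
  conjugacy \(\phi\) from \(T\) to \(T'\) with \(z'\circ\phi=z\).
\end{lemma}

\begin{proof}
  The measure algebra is separable.  We can therefore split \(\mathcal T\) into countably many
  subfamilies in each of which any two functions \((c_0,\dots,c_J)\circ z\) agree on a set of
  measure greater than \(1/2\).  Take two members of a subfamily.  Since
  \(\sum_{j>J}2^{-j}\le1/2\), there is a set of positive measure on which
  \(c_j\circ z=c_j\circ z'\) for all \(j\).  The set of \(x\) for which \(z(x)\) and \(z'(x)\) lie
  in the same orbit is invariant, so it is conull.

  By freeness, \(z\) and \(z'\) map orbits bijectively onto orbits.  Let \(\phi(x)\) be the unique
  point in the orbit of \(x\) with \(z'(\phi(x))=z(x)\).  Then \(\phi\) is a Borel bijection that
  preserves every orbit and intertwines \(T\) with \(T'\).  The measures \(\phi_*\mu\) and \(\mu\)
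  are \(T'\)-invariant and agree on invariant sets.  Hence they are equal.
\end{proof}

We will apply the lemma to systems of the following form.  Let \(P_j\) and \(A_j\), \(j\ge0\), be
finite sets, and let \(w_j:P_j\times A_{j+1}\to A_j\) be maps.  Equip \(Y=\prod_jP_j\) with the
uniform product measure \(\nu\), and put
\[Z=\bigl\{(p_j,a_j)_{j\ge0}: a_j=w_j(p_j,a_{j+1})\text{ for all }j\bigr\}.\]
We call the \(p_j\) \emph{digits} and the \(a_j\) \emph{labels}.  The projection \(Z\to Y\) maps
every tail class bijectively onto a tail class.  Suppose that a countable group acts freely on a
conull part of \(Y\), with the tail classes as orbits.  Over this part, the action lifts to a free
action on \(Z\) whose orbits are again the tail classes.  We call the result a \emph{coded system}.

The \emph{\(j\)-block} of a point of \(Y\) or \(Z\) consists of the points that agree with it in all
coordinates of index at least \(j\).  A \(j\)-block of \(Z\) has a well-defined label \(a_j\), and
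\(p_j\) is its position within its \((j+1)\)-block.  An equivariant map \(z:X\to Z\) transports
digits, labels, and blocks to \(X\).  When a second map \(z'\) is present, the objects it transports
are marked with a prime.

\section{Actions of amenable groups}
\label{sec:amenable}

Let \(\Gamma\) be an infinite amenable group with a finite symmetric generating set \(\Sigma\).  We
write \(B_r\) for the ball of radius \(r\) and use the distance \(|g'g^{-1}|\).  A nonempty finite
set \(W\subseteq\Gamma\) is \emph{\(\kappa\)-invariant} if at most \(\kappa|W|\) pairs
\((s,g)\in\Sigma\times W\) have \(sg\notin W\).  Such a set has at least \(1/\kappa\) elements.  A
\emph{window} is a finite set that contains the identity and is connected in the graph with edges
\(\{g,sg\}\).  Some connected component of a \(\kappa\)-invariant set is \(\kappa\)-invariant.
Translating it on the right, we get \(\kappa\)-invariant windows for every \(\kappa>0\).

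An \(\LL^1\) pair \((S,T)\) is a \emph{\(C\)-pair} if
\[\int d_T(x,S^gx)\,d\mu\le C|g|\quad\text{and}\quad\int d_S(x,T^gx)\,d\mu\le C|g|
  \qquad\text{for all }g\in\Gamma.\]
By the triangle inequality, every \(\LL^1\) pair is a \(C\)-pair for some integer \(C\).  We define
bijections \(\rho_x:\Gamma\to\Gamma\) by \(S^gx=T^{\rho_x(g)}x\).  The next lemma is the form of
Austin's derandomization~\cite{Aus} that we need.  It is important that \(\delta\) and
\(\mathcal M\) do not depend on the pair.

\begin{lemma}
  \label{lem:counting}
  For all \(C,\eps>0\) there is \(\delta>0\) such that, for every sufficiently invariant window
  \(W\), there is a set \(\mathcal M\) of at most \(e^{\eps|W|}\) partial maps \(W\to\Gamma\) with
  the following property.  For every \(C\)-pair \((S,T)\) there are sets \(X_1,X_2\) of measure at
  least \(1-\eps\) such that \(\rho_x|_E\in\mathcal M\) whenever \(x\in X_1\), \(E\subseteq W\),
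  \(|E|\le\delta|W|\), and \(S^Ex\subseteq X_2\).
\end{lemma}

\begin{proof}
  Put \(K=5C/\eps\).  Choose an integer \(r\ge1\) and a real \(t>0\) with
  \begin{equation}
    \label{eq:growth}
    tKr+\log\sum_{g\in\Gamma}e^{-t|g|}\le\frac{\eps}{4}|B_r|.
  \end{equation}
  If \(\Gamma\) is not virtually cyclic, then \(|B_r|/r\to\infty\)~\cite{WvdD}, so we can fix \(t\)
  for which the series converges and take \(r\) large.  If \(\Gamma\) is virtually cyclic, take
  \(t=1/r\) with \(r\) large; the series is then \(O(r)\), while \(|B_r|\ge r\).

  Let \(W\) be a window with \(|B_rW|\le2|W|\).  Let \(V\subseteq W\) be a maximal set that contains
  the identity and has pairwise distances greater than \(2r\).  Then \(|V|\le2|W|/|B_r|\).  As \(W\)
  is connected, there is a tree on \(V\) whose edges have length at most \(5r\).  For an edge
  \(\{v,v'\}\), the mean of
  \[|\rho_x(v')\rho_x(v)^{-1}|=d_T(S^vx,S^{v'}x)\]
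  is at most \(5Cr\).  By Markov's inequality, these lengths add up to at most \(Kr|V|\) on a set
  \(X_1\) of measure at least \(1-\eps\).  The increments along the tree determine \(\rho_x|_V\).
  By~\eqref{eq:growth}, the number of its possible values for \(x\in X_1\) is at most
  \[\Bigl(e^{tKr}\sum_{g\in\Gamma}e^{-t|g|}\Bigr)^{|V|}\le e^{\eps|W|/2}.\]

  Put \(R=2rC|B_{2r}|/\eps\).  The set \(X_2\) of points \(x\) with \(d_T(x,S^gx)\le R\) for all
  \(g\in B_{2r}\) has measure at least \(1-\eps\).  For each \(g\in W\), fix \(v(g)\in V\) within
  distance \(2r\).  If \(S^gx\in X_2\), then \(\rho_x(g)\in B_R\,\rho_x(v(g))\).  Given
  \(\rho_x|_V\), the number of choices for \(E\) and \(\rho_x|_E\) is thus at most
  \(\sum_{i\le\delta|W|}\binom{|W|}{i}|B_R|^i\).  This is at most \(e^{\eps|W|/2}\) if \(\delta\) is
  small in terms of \(R\) and \(\eps\).
\end{proof}

\subsection*{The base}
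By Downarowicz, Huczek, and Zhang~\cite{DHZ}, \(\Gamma\) has a free action of topological entropy
zero on a zero-dimensional compact metrizable space.  Fix an ergodic invariant measure.
By~\cite{Dye,OW}, we may identify the resulting probability space with \(Y=\{0,1\}^{\N}\), with its
uniform measure \(\nu\), so that the orbits are the tail classes.  This action has entropy zero, and
it has the following property.

\begin{itemize}
\item[(\(*\))] Let \(\tau\) be a measurable function from \(Y\) to a countable set, and let
  \(\eps>0\).  There are \(\kappa>0\) and a set \(Y_0\) with \(\nu(Y_0)\ge1-\eps\) such that, for
  every subset \(F_0\) of a \(\kappa\)-invariant set \(F\), there are at most \(e^{\eps|F|}\) words
  \((\tau(gy))_{g\in F_0}\) with \(F_0y\subseteq Y_0\).
\end{itemize}

Indeed, off a set of measure at most \(\eps\), the function \(\tau\) agrees with a locally constant
function on the compact model.  The number of words of that function grows subexponentially along
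every F{\o}lner sequence.

\subsection*{The construction}
Put
\[\theta_j=2^{-j-11},\quad q_0=2^{4/\theta_0},\quad h_0=\log q_0,\quad h_{j+1}=\theta_jh_j,\quad
  \eps_j=2^{-j}\min\Bigl(\frac1{32},\frac{h_{j+1}}{576}\Bigr).\]
For \(j\ge1\), let \(\delta_j\) be given by Lemma~\ref{lem:counting} for \(C=j\) and
\(\eps=\eps_j\).  We choose powers of two \(N_j\) and windows \(W_j\) in the order
\(N_0,N_1,W_1,N_2,W_2,\dots\).  Write
\[n_j=N_0\cdots N_{j-1},\qquad k_j=\theta_jN_j,\qquad q_{j+1}=q_j^{k_j},\]
so that \(n_0=1\) and \(\log q_j=h_jn_j\).  Grouping consecutive binary digits identifies \(Y\) with
\(\prod_jP_j\), where \(|P_j|=N_j\).  A \(j\)-block then has \(n_j\) points.

Choose \(N_j\) so large that Lemma~\ref{lem:code} applies to \(\theta_j,q_j,N_j\), and that
\[q_{j+1}\ge2^{4/\theta_{j+1}},\qquad n_{j+1}\ge1/\delta_{j+1},\qquad k_j\ge k_{j-1},\qquad
  k_j\ge2|W_{j-1}|,\]
where conditions involving undefined terms are omitted.  Let \(A_j=\F_{q_j}\), fix a bijection of
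\(A_{j+1}\) with \(\F_{q_j}^{k_j}\), and set \(w_j(p,a)=\langle v_p,a\rangle\), using the vectors
given by that lemma.

For \(j\ge1\), once \(N_j\) is chosen, apply (\(*\)) to \(\eps_j\) and the function
\[\tau_j(y)=\bigl(p_j(y),\ \{g\in\Gamma: gy\text{ lies in the \((j+1)\)-block of }y\}\bigr).\]
Denote the outcome by \(\kappa_j\) and \(Y_j\).  Choose a window \(W=W_j\) to which
Lemma~\ref{lem:counting} applies with \(C=j\) and \(\eps=\eps_j\), and with
\(e^{-\eps_j|W|}<2^{-j-2}\).  We also require the following for every \(j\)-pair \((S,T)\) and every
factor map from \(T\) to \(Y\).
\begin{itemize}
\item[(W1)] The set \(\rho_x(W)\) is \(\kappa_j\)-invariant with probability at least \(1-\eps_j\).
\item[(W2)] The mean number of \(g\in W\) for which the \((j+1)\)-block of \(S^gx\) is not contained
  in \(S^Wx\) is at most \(2\eps_j|W|\).
\end{itemize}
Every sufficiently invariant window will do.  Indeed, for \(f\in\Gamma\) and \(R>0\),
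\[\int\bigl|\{g\in W:T^fS^gx\notin S^Wx\}\bigr|\,d\mu\le\frac{j|f|}{R}|W|
  +\bigl|\{g\in W:B_Rg\not\subseteq W\}\bigr|.\]
So the left side is \(o(|W|)\) as \(W\) becomes invariant, uniformly over \(j\)-pairs.  For (W1),
use this with \(f\in\Sigma\) and apply Markov's inequality.  For (W2), let \(f\) range over a finite
set that contains the second component of \(\tau_j\) with probability at least \(1-\eps_j\).

Let \(Z\) be the resulting coded system.  Each map \(w_j(p,\cdot)\) carries the uniform measure to
the uniform measure.  Hence \(Z\) has a probability measure \(\zeta\) under which the digit sequence
\(y\) has law \(\nu\) and, given \(y\), each \(a_j\) is uniform.  The first \(j\) digits are uniform
and independent of \((p_i,a_i)_{i\ge j}\), so \(\zeta\) is invariant.

\begin{lemma}
  \label{lem:independent}
  Given \(y\), the labels of any family of at most \(k_j/2\) distinct \(j\)-blocks in the orbit are
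  independent and uniform.  The action on \((Z,\zeta)\) is ergodic and has entropy zero.
\end{lemma}

\begin{proof}
  The given blocks lie in the \(J\)-block of the base point for some \(J\), and its label is
  uniform.  At each level \(i\) with \(j\le i<J\), they lie in at most \(k_j/2\le k_i/2\) blocks.
  The first assertion follows from (C1) by descending induction on \(i\).

  Let \(f\) be a function of \(p_0,\dots,p_{j-1},a_j\).  Its average over the \(J\)-block is an
  average of \(n_J/n_j\) pairwise independent copies of \(\mathbb E(f\mid a_j)\).  It therefore
  tends to \(\int f\,d\zeta\) in \(\LL^2\) as \(J\to\infty\).  Such functions are dense, so the
  action is ergodic.

  Finally, let \(J\ge j\).  Given \(y\), the values of \(a_j\) on \(Fz\) are determined by the
  labels of the \(J\)-blocks that meet \(Fz\).  Along a F{\o}lner sequence, the mean number of these
  blocks is at most \((1+o(1))|F|/n_J\).  The entropy relative to \(Y\) is thus at most
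  \(\lim_Jh_J=0\).
\end{proof}

The following estimate says that agreement at one level propagates to the next.

\begin{proposition}
  \label{prop:amenable-step}
  Let \(j\ge1\), let \((S,T)\) and \((S,T')\) be \(j\)-pairs, and let \(z,z'\) be factor maps from
  \(T,T'\) to \((Z,\zeta)\).  Then the set
  \[D=\bigl\{a_j=a'_j\ \text{ and }\ (p_j,a_{j+1})\ne(p'_j,a'_{j+1})\bigr\}\]
  has measure at most \(2^{-j}\).
\end{proposition}

\begin{proof}
  Write \(\eta=2^{-j}\), \(\eps=\eps_j\), and \(W=W_j\), and suppose that \(\mu(D)>\eta\).  Let
  \(X_1,X_2\) and \(X'_1,X'_2\) be the sets of Lemma~\ref{lem:counting} for the two pairs.  Let
  \(y'(x)\in Y\) be the digit sequence of \(z'(x)\).  Define \(D_x\) to be the set of \(g\in W\)
  such that
  \[S^gx\in D\cap X_2\cap X'_2,\qquad y'(S^gx)\in Y_j,\]
  and the primed \((j+1)\)-block of \(S^gx\) lies in \(S^Wx\).  By (W2), the mean of \(|D_x|\) is at
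  least \((\eta-5\eps)|W|\).  Call \(x\) \emph{good} if \(|D_x|\ge\eta|W|/2\),
  \(x\in X_1\cap X'_1\), and \(\rho'_x(W)\) is \(\kappa_j\)-invariant.  The good points have measure
  at least \(\eta/2-8\eps\ge\eta/4\).

  For a good \(x\), choose a maximal \(E\subseteq D_x\) such that the points \(S^ex\), \(e\in E\),
  lie in distinct \(j\)-blocks and in distinct primed \(j\)-blocks.  The choice need not be
  measurable.  Let \(I'\) be the set of primed \((j+1)\)-blocks that meet \(S^Ex\).  Maximality
  gives \(|D_x|\le2n_j|E|\), and the blocks in \(I'\) lie in \(S^Wx\).  Therefore
  \begin{equation}
    \label{eq:sizes}
    \frac{\eta|W|}{4n_j}\le|E|\le\frac{|W|}{n_j}\le\delta_j|W|
    \qquad\text{and}\qquad
    448k_j|I'|\le\frac{448\,\theta_j|W|}{n_j}\le|E|.
  \end{equation}
  The \emph{record} of \(x\) is the triple
  \[\gamma=\rho_x|_E,\qquad\gamma'=\rho'_x|_E,\qquad\bigl(\tau_j(\gamma'(e)y'(x))\bigr)_{e\in E}.\]
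  By Lemma~\ref{lem:counting}, \(\gamma\) and \(\gamma'\) belong to \(\mathcal M\).  For each
  \(\gamma'\) that occurs, we can fix a \(\kappa_j\)-invariant set of size \(|W|\) containing
  \(\gamma'(E)\).  Then (\(*\)) leaves at most \(e^{\eps|W|}\) possibilities for the third entry.
  So there are at most \(e^{3\eps|W|}\) records.

  Fix a record \(R\).  It determines the digits \(p'_e=p'_j(S^ex)\).  It also determines the
  partition of \(E\) into primed \((j+1)\)-blocks, since \(e\) and \(f\) share a block exactly when
  \(\gamma'(f)\gamma'(e)^{-1}\) belongs to the set recorded at \(e\).  Thus \(R\) determines an
  injection \(e\mapsto(i'_e,p'_e)\), up to the names of the blocks.

  For \(\xi\in Z\), let \(i_e\) be the \((j+1)\)-block of \(\gamma(e)\xi\), and let
  \(p_e=p_j(\gamma(e)\xi)\).  Define \(Z_R\) to be the set of \(\xi\) for which
  \(e\mapsto(i_e,p_e)\) is injective and the labels of the blocks \(i_e\) form an admissible
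  labeling of the resulting diagram.  The diagram depends only on \(R\) and the digits of \(\xi\).
  It involves at most \(|W|\le k_{j+1}/2\) blocks \(i_e\).  By Lemma~\ref{lem:independent}, their
  labels are independent and uniform given the digits.  Lemma~\ref{lem:matching}
  and~\eqref{eq:sizes} yield
  \[\zeta(Z_R)\le q_j^{-\theta_j|E|/36}\le\exp\bigl(-\eta h_{j+1}|W|/144\bigr)\le e^{-4\eps|W|}.\]

  If a good point \(x\) has record \(R\), then \(z(x)\in Z_R\).  Indeed, \(S^Ex\subseteq D\), so the
  primed labels witness~\eqref{eq:admissible}.  Since \(z_*\mu=\zeta\), we conclude that
  \[\eta/4\le\sum_R\zeta(Z_R)\le e^{-\eps|W|},\]
  contrary to the choice of \(W\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for \(G=\Gamma\)]
  Every extension of \(Z\) that is \(\LL^1\) orbit equivalent to \(S\) is conjugate to an action
  \(T\) that forms a \(C\)-pair with \(S\) for some integer \(C\ge1\).  Fix \(C\), and consider all
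  such \(T\) together with their factor maps to \(Z\).  By Proposition~\ref{prop:amenable-step},
  Lemma~\ref{lem:countability} applies to this family with \(\Omega=Z\), \(c_j=(p_j,a_{j+1})\), and
  \(J=C\).  The assertion about full groups follows from~\cite[Prop.~4.21]{LMS}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonclassification}]
  We use the following facts about the Polish space of actions of \(\Gamma\); see~\cite{FW}.  Every
  free ergodic action has a dense conjugacy class.  The free weakly mixing actions of entropy zero
  form a dense \(G_\delta\) set \(\mathcal A\), on which conjugation is turbulent.  The actions
  disjoint from a given ergodic action form a \(G_\delta\) set, an observation going back
  to~\cite{dJ}.  We also use that Bernoulli shifts are disjoint from actions of entropy zero, and
  that the Pinsker factor of a product is the product of the Pinsker factors~\cite{GTW}.

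  Let \(\mathcal B\) be a Bernoulli shift of entropy \(h\), trivial if \(h=0\).  For
  \(U\in\mathcal A\), the action \(\Theta(U)=U\times Z\times\mathcal B\) is free, ergodic, and of
  entropy \(h\).  The map \(\Theta\) is continuous and respects conjugacy.

  We claim that, for every free ergodic \(S\), the set of \(U\) such that \(\Theta(U)\) is \(\LL^1\)
  orbit equivalent to \(S\) is meager.  By Theorem~\ref{thm:main}, it is enough to treat the set of
  \(U\) such that \(\Theta(U)\) is conjugate to a fixed \(\Theta(U_0)\).  Comparing Pinsker factors,
  we see that each such \(U\) is a factor of \(U_0\times Z\), and hence is not disjoint from it.
  But the actions disjoint from \(U_0\times Z\) form a \(G_\delta\) set that contains all conjugates
  of a nontrivial Bernoulli shift.  This set is comeager, and the claim follows.

  The set of pairs \((U,U')\) such that \(\Theta(U)\) and \(\Theta(U')\) are \(\LL^1\) orbit
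  equivalent is analytic and has meager sections.  It is meager by the Kuratowski--Ulam theorem, and
  Mycielski's theorem gives a Cantor set of pairwise unrelated \(U\).  Finally, suppose that an
  equivalence relation as in the statement were classifiable by countable structures.  By Hjorth's
  turbulence theorem~\cite{Hj1}, \(\Theta\) would send a comeager set into one of its classes.  This
  contradicts the claim.
\end{proof}

\section{Multidimensional flows}
\label{sec:flows}

We now give a second construction, for \(\R^d\), which is flexible enough to be placed in any
Kakutani class.  Lebesgue measure is denoted by \(\lambda\), and integer parts of vectors are taken
coordinatewise.  For a cube \(Q\), we write \(3Q\) for the concentric cube with three times the side.

Let \(T\) and \(T'\) be free ergodic flows on \((X,\mu)\) with the same orbits.  As in~\cite{Slu},
there is a constant \(c>0\) such that, on almost every orbit, passing from \(T\)-coordinates to
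\(T'\)-coordinates multiplies Lebesgue measure by \(c\).  To recall why, each time map of \(T'\)
preserves the Lebesgue measure of \(T\) on almost every orbit~\cite[Prop.~4.13]{LMS}.  By Fubini's
theorem, this \(\sigma\)-finite measure is invariant under almost all, hence all, translations in
\(T'\)-coordinates.  It is thus a multiple of \(\lambda\), and the multiple is constant by
ergodicity.

The first lemma is a coarse form of the pointwise inequality for Sobolev functions~\cite{Haj}.

\begin{lemma}
  \label{lem:tame}
  For every \(\LL^1\) pair of flows \((S,T)\) there is \(C\) such that, for every \(t\ge1\), there
  is a set of measure at least \(1-C/t\) in which any two points of the same orbit satisfy
  \[t^{-1}\bigl(1+d_S(x,y)\bigr)\le1+d_T(x,y)\le t\bigl(1+d_S(x,y)\bigr).\]
\end{lemma}

\begin{proof}
  The function \(v\mapsto\int d_T(x,S^vx)\,d\mu\) is finite, measurable, symmetric, and subadditive.
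  As in~\cite{Slu}, Steinhaus's theorem shows that it is locally bounded.  Hence
  \(f(x)=\int_{|v|\le2}d_T(x,S^vx)\,dv\) is integrable.  Put \(Q_n=[-n,n]^d\) and
  \[M(x)=f(x)+\sup_{n\ge1}\,(2n)^{-d}\int_{Q_n}f(S^vx)\,dv.\]
  Wiener's maximal inequality gives \(\mu(M>t)=O(1/t)\).

  Let \(\Delta(U,V)\) be the mean of \(d_T(S^ux,S^vx)\) over \(u\in U\) and \(v\in V\), where \(U\)
  and \(V\) are cubes or points.  It satisfies the triangle inequality.  If \(U\) and \(V\) are
  equal or adjacent unit lattice cubes, then \(\Delta(U,V)\le\int_Uf(S^ux)\,du\).  Join each ordered
  pair of unit cubes in \(Q_n\) by the path that corrects one coordinate at a time.  A given cube
  lies on at most \(d(2n)^{d+1}\) of these \((2n)^{2d}\) paths, so
  \(\Delta(Q_n,Q_n)\le2dnM(x)\).  It follows that \(\Delta(U,V)=O(nM(x))\) for all cubes
  \(U,V\subseteq Q_n\) of side at least \(n\).

  Let \(y=S^vx\), and let \(n\ge1\) be the least power of two with \(n\ge|v|\).  Passing through
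  \(Q_1,Q_2,Q_4,\dots\) gives \(\Delta(0,Q_n)=O(nM(x))\).  Likewise,
  \(\Delta(v,v+Q_n)=O(nM(y))\).  Also \(\Delta(Q_n,v+Q_n)=O(nM(x))\), as both cubes lie in
  \(Q_{2n}\).  Thus
  \[d_T(x,y)=O\bigl((M(x)+M(y))(1+d_S(x,y))\bigr),\]
  with a constant depending only on \(d\).  Restrict to a sublevel set of \(M\), and repeat the
  argument with \(S\) and \(T\) exchanged.
\end{proof}

We call a pair that satisfies the conclusion of Lemma~\ref{lem:tame} \emph{\(C\)-tame}.  The next
lemma provides patterns that can be matched only in the obvious way.  The lemma after it shows that
the obvious matching of two dilates of a pattern is incompatible with the wrong volume ratio.

\begin{lemma}
  \label{lem:pattern}
  Let \(\Lambda\ge1\) be an integer and let \(\eta>0\).  There is \(K\ge2\) such that, for
  \(|A|=K\), all large \(N\), and \(P=\{0,\dots,N-1\}^d\), there are maps \(u^0,u^1:P\to A\) with
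  the following properties.
  \begin{itemize}
  \item[(U1)] Each of them takes each value at most \(\eta N^d\) times.
  \item[(U2)] Let \(\iota,\iota'\in\{0,1\}\), let \(E\subseteq P\), and let \(g:E\to P\) be
    \(\Lambda\)-Lipschitz.  If \(u^\iota(p)=u^{\iota'}(g(p))\) and \((\iota,p)\ne(\iota',g(p))\) for
    all \(p\in E\), then \(|E|\le\eta N^d\).
  \end{itemize}
\end{lemma}

\begin{proof}
  Choose all values independently and uniformly.  If \(K>1/\eta\), then (U1) holds with probability
  tending to one.  A map \(g\) as in (U2) extends to a \(\Lambda\)-Lipschitz map \(P\to P\): in the
  \(i\)-th coordinate, take the smaller of \(N-1\) and \(\min_{e\in E}(g_i(e)+\Lambda|p-e|)\).  The
  extension is determined by one value and its increments along a spanning tree of \(P\).  So the
  number of quadruples \((\iota,\iota',E,g)\) is at most
  \(4\cdot2^{N^d}N^d(2\Lambda+1)^{dN^d}\).

  Fix a quadruple, and join \((\iota,p)\) to \((\iota',g(p))\) for each \(p\in E\).  A component
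  with \(m\ge2\) vertices is monochromatic with probability \(K^{1-m}\le K^{-m/2}\).  These
  components cover \(\{\iota\}\times E\), so all the equalities hold with probability at most
  \(K^{-|E|/2}\).  A union bound finishes the proof once \(K^{\eta/2}>2(2\Lambda+1)^d\).
\end{proof}

\begin{lemma}
  \label{lem:volume}
  Let \(\Lambda,\ell\ge1\), let \(r\ge1\) be an integer, and let \(Q\subseteq\R^d\) be a cube of
  side at least \((6\Lambda)^r\ell\).  Let \(\pi\) be a Borel bijection of \(\R^d\) that multiplies
  \(\lambda\) by \(c\) and satisfies \(|\pi(u)-\pi(v)|\le\Lambda(1+|u-v|)\) on a Borel set \(H\).
  Suppose that \(|\pi(u)-\beta u|\le\ell\) on a Borel set \(F\subseteq Q\cap H\), where
  \(\beta\ge1/2\) and \(\beta^d\le(1-\alpha)c\) for some \(\alpha>0\).  Then
  \[\alpha\lambda(F)\le\lambda(3Q)/r+\lambda(3Q\setminus H).\]
\end{lemma}

\begin{proof}
  For \(0\le i\le r\), let \(F_i\subseteq3Q\) be the open neighborhood of \(F\) of radius
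  \(\ell_i=(6\Lambda)^i\ell\).  Choose \(i<r\) with
  \(\lambda(F_{i+1}\setminus F_i)\le\lambda(3Q)/r\).  If \(u\in H\), \(v\in F\), and
  \(|u-v|<\ell_i\), then
  \[|\pi(u)-\beta v|<\Lambda(1+\ell_i)+\ell\le3\Lambda\ell_i\le\beta\ell_{i+1}.\]
  Hence \(\pi(F_i\cap H)\subseteq\beta F_{i+1}\), and so
  \(\lambda(F_i\cap H)\le(1-\alpha)\lambda(F_{i+1})\).  It follows that
  \[\alpha\lambda(F)\le\lambda(F_{i+1})-\lambda(F_i\cap H)
    \le\lambda(F_{i+1}\setminus F_i)+\lambda(3Q\setminus H).\qedhere\]
\end{proof}

\subsection*{The construction}
For \(j\ge0\), put
\[\eta_j=2^{-j}/10,\qquad\sigma_j=\eta_j/(4d),\qquad\Lambda_j=\bigl(2(j+1)/\eta_j\bigr)^2,\qquad
  b_j=(2\Lambda_j+2)^d.\]
Let \(K_j\) be given by Lemma~\ref{lem:pattern} for \(\Lambda=9\Lambda_j\) and
\(\eta=\eta_j/(2^db_j)\).  Choose sets \(A_j\) of size \(K_j\) such that
\(A_{j+1}\subseteq[1,1+\sigma_j^2]\) and the numbers \((a'/a)^d\), for ordered pairs \(a\ne a'\) in
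\(A_{j+1}\), are all different.  Take \(\alpha_j\in(0,1)\) so small that every interval of the form
\(\bigl((1-\alpha_j)c,\ c/(1-\alpha_j)\bigr)\) contains at most one of these numbers.  Put
\[r_j=\bigl\lceil3^db_j/(\alpha_j\eta_j)\bigr\rceil,\qquad\Lambda_j^*=\bigl(2(j+1)r_j\bigr)^2.\]
Finally, choose an integer
\[N_j\ge\max\bigl(\sigma_j^{-2},\ K_{j+1},\ 9(6\Lambda_j^*)^{r_j}\bigr)\]
so large that Lemma~\ref{lem:pattern} yields patterns \(u_j^0,u_j^1:P_j\to A_j\) on
\(P_j=\{0,\dots,N_j-1\}^d\).

Let \(L_j=N_0\cdots N_{j-1}\).  The map \((p_j)\mapsto\sum_jL_jp_j\) identifies \(Y=\prod_jP_j\)
with the odometer \(\varprojlim\Z^d/L_j\Z^d\).  Off a null set, its \(\Z^d\)-orbits are the tail
classes.  For \(\omega\in\{0,1\}^{\N}\), let \(Z_\omega\) be the coded system given by
\begin{equation}
  \label{eq:dilation-code}
  w_j(p,a)=u_j^{\omega_j}\bigl(\lfloor p/a\rfloor\bigr).
\end{equation}
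Thus a block with label \(a\) displays the pattern dilated by \(a\).  Let
\(\widetilde Z_\omega=Z_\omega\times[0,1)^d\) be the suspension flow.  In its orbits, the
\(j\)-blocks form a grid of cubes of side \(L_j\).

\begin{proposition}
  \label{prop:flow-step}
  Let \(j\ge1\), and let \((S,T)\) and \((S,T')\) be \(j\)-tame pairs of ergodic flows.  Let
  \(z,z'\) be equivariant maps from \(T,T'\) to \(\widetilde Z_\omega,\widetilde Z_{\omega'}\).
  Then the set
  \[D=\bigl\{a_j=a'_j\ \text{ and }\ (\omega_j,p_j,a_{j+1})\ne(\omega'_j,p'_j,a'_{j+1})\bigr\}\]
  has measure at most \(2^{-j}\).
\end{proposition}

\begin{proof}
  By tameness, there is a set \(H_0\) of measure at least \(1-\eta_j\) on which \(1+d_T\) and
  \(1+d_{T'}\) are within a factor \(\Lambda_j\) of each other.  There is also a set \(H\) of
  measure at least \(1-1/r_j\ge1-\eta_j\) on which they are within a factor \(\Lambda_j^*\).

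  We use \(Q\) for \((j+1)\)-blocks and \(Q'\) for primed ones.  The set \(Q\cap H_0\) has
  \(d_{T'}\)-diameter at most \(2\Lambda_jL_{j+1}\), so it meets at most \(b_j\) blocks \(Q'\).  The
  same holds with the roles exchanged.  Note also that the measure of a subset of \(X\) is the mean,
  over \(x\), of its relative Lebesgue measure in the block of \(x\).

  Let \(\xi(x)\in[0,L_{j+1})^d\) be the position of \(x\) in its block \(Q\), and call
  \(m=\lfloor p_j/a_{j+1}\rfloor\) the \emph{address} of \(x\).  Then \(a_j=u_j^{\omega_j}(m)\) and
  \begin{equation}
    \label{eq:address}
    \xi-a_{j+1}L_jm\in[0,3L_j)^d.
  \end{equation}
  At most \(2^d\) of the \(j\)-blocks in \(Q\) have a given address.  Define \(\xi'\) and \(m'\) in
  the same way.  The set \(D\) is covered by
  \begin{align*}
    D_1&=\{a_j=a'_j,\ (\omega_j,m)\ne(\omega'_j,m')\},\\
    D_2&=\{m=m',\ a_{j+1}=a'_{j+1},\ p_j\ne p'_j\},\\
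    D_3&=\{m=m',\ a_{j+1}\ne a'_{j+1}\}.
  \end{align*}

  To bound \(D_1\), fix \(Q\) and \(Q'\).  For each address \(m\) that occurs in
  \(D_1\cap H_0\cap Q\cap Q'\), pick a point of this set with that address, and let \(g(m)\) be its
  primed address.  Consider two picked points whose addresses are at distance \(n\ge1\).
  By~\eqref{eq:address}, their \(d_T\)-distance is at most \(5L_jn\), so their \(d_{T'}\)-distance
  is at most \(6\Lambda_jL_jn\).  By~\eqref{eq:address} again, their primed addresses are within
  \(9\Lambda_jn\).  Thus \(g\) is \(9\Lambda_j\)-Lipschitz, and (U2) bounds the number of addresses
  by \(\eta_jN_j^d/(2^db_j)\).  Summing over \(Q'\) gives \(\mu(D_1\cap H_0)\le\eta_j\).

  On \(D_2\), some coordinate of \(p_j\) lies in a two-element fiber of the map
  \(t\mapsto\lfloor t/a_{j+1}\rfloor\) on \(\{0,\dots,N_j-1\}\).  There are at most
  \(\sigma_j^2N_j+1\le2\sigma_j^2N_j\) such fibers.  Hence \(\mu(D_2)\le4d\sigma_j^2\le\eta_j\).

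  It remains to bound \(D_3\).  Let \(c\) be the factor by which the passage from \(T\)-coordinates
  to \(T'\)-coordinates multiplies \(\lambda\), and put \(\beta=a'_{j+1}/a_{j+1}\in[1/2,2]\).  By
  the choice of \(\alpha_j\), every pair of distinct labels, with at most one exception, satisfies
  \begin{equation}
    \label{eq:alternatives}
    \beta^d\le(1-\alpha_j)c\qquad\text{or}\qquad\beta^{-d}\le(1-\alpha_j)c^{-1}.
  \end{equation}
  By (U1) at level \(j+1\), each value of \(a_{j+1}\) has probability at most \(\eta_j\).  So the
  exceptional pair contributes at most \(\eta_j\).

  Suppose that the labels of \(Q\) and \(Q'\) satisfy the first inequality
  in~\eqref{eq:alternatives}.  Place the origins of the two coordinate systems at the lower corners
  of \(Q\) and \(Q'\), and let \(\pi\) be the change of coordinates.  On
  \(F=D_3\cap H_0\cap H\cap Q\cap Q'\), Equation~\eqref{eq:address} gives
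  \(|\xi'-\beta\xi|\le9L_j\).  By the choice of \(N_j\), Lemma~\ref{lem:volume} applies with
  \(\Lambda=\Lambda_j^*\), \(\ell=9L_j\), and \(r=r_j\).  It gives
  \[\lambda(F)\le\alpha_j^{-1}\bigl(\lambda(3Q)/r_j+\lambda(3Q\setminus H)\bigr).\]
  Sum over the at most \(b_j\) relevant blocks \(Q'\), and average over \(Q\).  The mean of
  \(\lambda(3Q\setminus H)/\lambda(Q)\) is \(3^d\mu(X\setminus H)\le3^d/r_j\).  So this part of
  \(D_3\cap H_0\cap H\) has measure at most \(2\cdot3^db_j/(\alpha_jr_j)\le2\eta_j\).  The second
  inequality in~\eqref{eq:alternatives} is treated by exchanging \(T\) and \(T'\).

  Adding the complements of \(H_0\) and \(H\), we get \(\mu(D)\le9\eta_j<2^{-j}\).
\end{proof}

\begin{corollary}
  \label{cor:flows}
  Let \(S\) be a free ergodic \(\R^d\)-flow.  Consider the flows that are \(\LL^1\) orbit equivalent
  to \(S\) and admit an equivariant map to some \(\widetilde Z_\omega\).  They fall into countably
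  many conjugacy classes, and only countably many \(\omega\) occur.
\end{corollary}

\begin{proof}
  By Lemma~\ref{lem:tame}, each such flow has a conjugate that forms a \(C\)-tame pair with \(S\)
  for some integer \(C\ge1\).  For fixed \(C\), apply Lemma~\ref{lem:countability} with
  \(\Omega=\bigsqcup_\omega\widetilde Z_\omega\), \(c_j=(\omega_j,p_j,a_{j+1})\), and \(J=C\).  Its
  hypothesis holds by Proposition~\ref{prop:flow-step}.  The identity \(z'\circ\phi=z\) shows that
  \(\omega\) is constant on each subfamily.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for \(G=\R^d\)]
  Fix \(\omega\) and an ergodic invariant probability measure on \(Z_\omega\); one is supplied by
  Proposition~\ref{prop:embedding} below.  Counting the labels of \(J\)-blocks as in
  Lemma~\ref{lem:independent} bounds its entropy by \(\lim_JL_J^{-d}\log K_J=0\).  The suspension is
  therefore a free ergodic flow of entropy zero, and Corollary~\ref{cor:flows} gives the required
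  property.  The assertion about full groups again follows from~\cite[Prop.~4.21]{LMS}.
\end{proof}

\section{Splitting Kakutani classes}
\label{sec:kakutani}

Let \(T\) be a free action of \(\Z^d\).  We write it additively, and \(y-x\) denotes the vector that
takes \(x\) to \(y\).  Following del Junco and Rudolph~\cite{dJR}, an action is \emph{evenly
  Kakutani equivalent} to \(T\) if it is conjugate to a free action \(S\) that has the same orbits
as \(T\) and satisfies the following condition.  For every \(\eps>0\), there are \(n\) and a set
\(A\) with \(\mu(A)>1-\eps\) such that
\[|v-(y-x)|\le\eps|y-x|\qquad\text{whenever }x,y\in A,\ y=S^vx,\text{ and }|y-x|\ge n.\]
This is an equivalence relation.  We obtain such actions as limits of rearrangements of towers, in
the manner of~\cite{FF}.

\begin{lemma}
  \label{lem:limit}
  Let \(\Psi_j\), \(j\ge0\), be elements of the full group of \(T\), and let
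  \(\sum_j\eps_j<\infty\).  Suppose that there are sets \(G_j\) with \(\mu(G_j)\ge1-\eps_j\) such
  that
  \[|(\Psi_jy-\Psi_jx)-(y-x)|\le\eps_j|y-x|\qquad\text{for all }x,y\in G_j\text{ in the same orbit}.\]
  Put \(\Phi_j=\Psi_{j-1}\cdots\Psi_0\).  Then there is an action \(S\), evenly Kakutani equivalent
  to \(T\), such that \(y=S^vx\) if and only if \(\Phi_jy-\Phi_jx=v\) for all large \(j\).
\end{lemma}

\begin{proof}
  By the Borel--Cantelli lemma, we may assume that for every \(x\) and \(v\) we have
  \(\Phi_jx+v\in G_j\) for all large \(j\).  Since eventually \(\eps_j|v|<1\), it follows that
  \(\Psi_j(\Phi_jx+v)=\Phi_{j+1}x+v\) for large \(j\).  So the sequence \(\Phi_j^{-1}(\Phi_jx+v)\)
  is eventually constant.  Its final value \(S^vx\) defines a free action by elements of the full
  group.

  For \(x,y\) in the same \(T\)-orbit, the integer vectors \(v_j=\Phi_jy-\Phi_jx\) satisfy
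  \(|v_{j+1}-v_j|\le\eps_j|v_j|\) for large \(j\).  They are therefore bounded, and hence eventually
  equal to some \(v\).  Thus \(S\) and \(T\) have the same orbits.

  Given \(\eps>0\), choose \(J\) with \(\prod_{j\ge J}(1+\eps_j)<1+\eps/2\).  For large \(R\), the
  set
  \[A=\{x:|\Phi_Jx-x|\le R\text{ and }\Phi_jx\in G_j\text{ for all }j\ge J\}\]
  has measure greater than \(1-\eps\).  For \(x,y\in A\), we have \(|v_J-(y-x)|\le2R\) and
  \(|v-v_J|\le\eps|v_J|/2\).  This gives the required estimate when \(|y-x|\) is large.
\end{proof}

\begin{proposition}
  \label{prop:embedding}
  For every \(\omega\), every free ergodic action \(T\) of \(\Z^d\) is evenly Kakutani equivalent to
  an action that admits an equivariant map to \(Z_\omega\).
\end{proposition}

\begin{proof}
  We first arrange that the odometer \(Y\) is a factor.  Choose integers \(M_j\ge4^jL_j\) with
  \(M_{j+1}\ge2^jM_j\).  For each \(j\), Rokhlin's lemma gives a measurable family of disjoint cubes
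  of side \(M_j\) in the orbits, covering a set of measure at least \(1-2^{-j}\).  Call them
  \(j\)-cubes.  Let \(f_j(x)\in\Z^d\) be the position of \(x\) in its \(j\)-cube, or \(0\) if there
  is none.

  On a \(j\)-cube contained in a \((j+1)\)-cube, \(f_j-f_{j+1}\) is constant, and is congruent
  modulo \(L_j\) to some \(v\in[0,L_j)^d\).  Let \(\Psi_j\) act on this cube as translation by \(v\)
  modulo \(M_j\), and as the identity outside such cubes.  Let \(G_j\) consist of the points of such
  cubes at distance greater than \(2^jL_j\) from the complement of their cube.  Then
  \(\mu(X\setminus G_j)=O(2^{-j})\).  Two points of \(G_j\) in the same cube have the same
  displacement.  Two points in different cubes are more than \(2^jL_j\) apart, and their
  displacements differ by less than \(L_j\).  So Lemma~\ref{lem:limit} applies.

  On \(G_j\) we have \(f_{j+1}\circ\Psi_j\equiv f_j\pmod{L_j}\).  Hence \(f_j(\Phi_jx)\) converges
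  in \(Y\) for almost every \(x\).  The limit is equivariant for the new action, since
  \(f_j(\Phi_jx+v)=f_j(\Phi_jx)+v\) for each \(v\) and all large \(j\).

  We may now assume that \(T\) itself has \(Y\) as a factor, with digits \(p_j(x)\).  For
  \(a\in A_{j+1}\), choose a permutation \(\pi_{j,a}\) of \(P_j\) that sends \(p\) to
  \(\lceil ap\rceil\) whenever this vector lies in \(P_j\).  This is possible because
  \(\lfloor\lceil ap\rceil/a\rfloor=p\).  Put
  \[\hat a_j(x)=u_j^{\omega_j}(p_j(x)),\qquad\hat p_j(x)=\pi_{j,\hat a_{j+1}(x)}(p_j(x)).\]
  Define a new sequence \(\Psi_j\) by moving \(x\) within its \((j+1)\)-block so that the digit
  \(p_j(x)\) becomes \(\hat p_j(x)\) and all other digits are kept.  It is a bijection, since
  \(\hat a_{j+1}\) is constant on \((j+1)\)-blocks.

  To check the hypothesis of Lemma~\ref{lem:limit}, write \(\sigma=\sigma_j\), \(N=N_j\), and
  \(a=\hat a_{j+1}(x)\).  For an integer \(t\), put \(s(t)=\lceil(a-1)t\rceil\), so that
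  \(\lceil at\rceil=t+s(t)\).  On \([0,N]\), the function \(s\) is nondecreasing with values in
  \([0,2\sigma^2N]\).  Let \(G_j\) be the set of \(x\) such that every coordinate \(t\) of
  \(p_j(x)\) lies in \([\sigma N,(1-\sigma)N]\) and \(s\) is constant on the integers within
  \(1/\sigma\) of \(t\).  Since \(1/\sigma\le\sigma N\) and \(s\) has at most \(2\sigma^2N\) jumps
  on \([0,N]\), we have \(\mu(X\setminus G_j)=O(\sigma)\).  On \(G_j\) we have
  \(\hat p_j=\lceil ap_j\rceil\), and the coordinates of the displacement are the numbers
  \(L_js(t)\).

  Let \(x,y\in G_j\) lie in the same orbit.  If they lie in different \((j+1)\)-blocks, then
  \(|y-x|\ge\sigma L_{j+1}\), and their displacements differ by at most
  \(2\sigma^2L_{j+1}\le2\sigma|y-x|\).  Suppose that they lie in the same block, and let \(t,t'\) be
  corresponding coordinates of their digits.  If \(s(t)\ne s(t')\), then \(|t-t'|>1/\sigma\), and so
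  \[L_j|s(t)-s(t')|\le L_j\bigl(\sigma^2|t-t'|+1\bigr)\le2\sigma L_j|t-t'|\le4\sigma|y-x|.\]
  Since \(\sum_j\sigma_j<\infty\), Lemma~\ref{lem:limit} produces an action \(S\).

  The point \(\Phi_Jx\) has digits \(\hat p_0(x),\dots,\hat p_{J-1}(x),p_J(x),p_{J+1}(x),\dots\).
  Almost every \(x\) lies in \(G_j\) for all large \(j\), and for these \(j\)
  Equation~\eqref{eq:dilation-code} gives
  \[w_j\bigl(\hat p_j(x),\hat a_{j+1}(x)\bigr)=u_j^{\omega_j}(p_j(x))=\hat a_j(x).\]
  There is thus a unique \(z(x)\in Z_\omega\) whose digits are the \(\hat p_j(x)\) and whose labels
  equal \(\hat a_j(x)\) for all large \(j\).  If \(y=S^vx\), then \(x\) and \(y\) lie in a common
  \(J\)-block for all large \(J\).  Hence \(z(x)\) and \(z(y)\) are tail equivalent, and for large
  \(J\)
  \[\sum_{j<J}L_j\bigl(\hat p_j(y)-\hat p_j(x)\bigr)=\Phi_Jy-\Phi_Jx=v.\]
  So \(z\) is \(S\)-equivariant.
\end{proof}

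\begin{proof}[Proof of Theorem~\ref{thm:kakutani}]
  For each \(\omega\in\{0,1\}^{\N}\), let \(S_\omega\) be the action given by
  Proposition~\ref{prop:embedding}.  Its suspension maps equivariantly to \(\widetilde Z_\omega\).
  By Corollary~\ref{cor:flows}, each of these suspensions is \(\LL^1\) orbit equivalent to only
  countably many members of the family.  A maximal pairwise inequivalent subfamily therefore has the
  cardinality of the continuum.

  If two \(\Z^d\)-actions on \(X\) form an \(\LL^1\) pair, then so do their suspensions on
  \(X\times[0,1)^d\).  Hence the corresponding actions \(S_\omega\) are also pairwise not \(\LL^1\)
  orbit equivalent.  By~\cite[Prop.~4.21]{LMS}, their \(\LL^1\) full groups are pairwise
  nonisomorphic.
\end{proof}

\end{document}
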